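# The Circular Law at Arbitrary Sparsity: Spectra of Generally Correlated and Noncentral Non-Hermitian Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-Hermitian random matrices with unequal variances model weighted networks, disordered lattices, and cascaded channels. They are expected to obey the circular law when the variance profile is doubly stochastic with small entries. For arbitrary such profiles, the best result known to us needs variances below $n^{-5/6}$, even for Gaussian entries. We prove the circular law as soon as the largest variance tends to zero. The entries need two moments and a mild continuity condition, which every bounded density satisfies. Some such condition is necessary: for entries with an atom at zero, we construct doubly stochastic profiles with variances at most $n^{-1/3+o(1)}$ for which almost all eigenvalues vanish. These two results answer a question of Tikhomirov. The positive result comes from a deterministic equivalent for matrices whose independent columns have general means and covariances. We also identify the limit for profiles that are not doubly stochastic, and treat band matrices and products of any depth.

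## I. Introduction

The eigenvalues of a non-Hermitian matrix govern the long-time behavior of the linear system it defines. The basic random model is the $n\times n$ matrix with entries $X_{ij}/\sqrt n$, where the $X_{ij}$ are independent and identically distributed (i.i.d.) with mean zero and variance one. Its empirical spectral distribution (ESD) converges to the uniform measure on the unit disc. This is the circular law [1]–[3].

In most large systems, however, each component interacts with only a small fraction of the others. This leads to the matrix
$$Y=\big(\sqrt{s_{ij}}\,X_{ij}\big)_{i,j\le n},\tag{1}$$
where the variance profile $S=(s_{ij})$ is deterministic and may be very sparse. Among the open problems of his ICM survey [4], Tikhomirov asked whether the circular law holds whenever $S$ is doubly stochastic and $\max s_{ij}\le n^{-c}$ for some $c>0$.

We show that the answer is yes for sufficiently continuous entries, even if $\max s_{ij}\to0$ arbitrarily slowly. For general entries, the answer is no.

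### A. Related Works

*1) Variance Profiles:* The limiting ESD is known when all variances are of order $1/n$ [6]. Cook, Hachem, Najim, and Renfrew [7] allowed zero variances, assuming $s_{ij}=O(1/n)$, a moment of order greater than four, and an admissibility condition on the profile.

For block band and periodic band matrices, the circular law was proved at bandwidths of about $n^{32/33}$ in [8] and $n^{33/34}$ in [9]. Han reached bandwidth $n^{1/2+c}$ for a class of band profiles [11], and slowly growing bandwidths for one-dimensional block models by transfer matrices [12]. These results use the geometry of the profile. For an arbitrary doubly stochastic profile, the best result we know is that of Han [10]. It requires $\max s_{ij}\le n^{-\gamma}$, with $\gamma>5/6$ for Gaussian entries and $\gamma>8/9$ in the sub-Gaussian setting. The obstacle is the control of the small singular values of $Y-zI$.

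*2) Random Determinants:* Barvinok [13] exposed Gaussian vectors one at a time to show that a squared determinant is typically within a factor $e^{O(n)}$ of its mean. The factor was reduced to $e^{o(n)}$ for comparable variances [14] and for dense, well-connected profiles [15]. Computing an ESD by exchanging $\mathbb E$ and $\log$ is a familiar heuristic; see [16]. We justify this exchange without any connectivity assumption.

*3) Generally Correlated and Noncentral Matrices:* Zhuang, Zhang, Xu, and Song [5] studied sample covariance matrices whose independent columns $\xi_j$ have their own means $a_j$ and covariances $\Omega_j$. Their analysis runs a martingale over the columns and replaces each quadratic form $\xi_j^HQ_j\xi_j$ by $a_j^HQ_ja_j+\operatorname{Tr}\Omega_jQ_j$, where $Q_j$ is the resolvent without column $j$.

The matrix $Y-zI$ has exactly this column structure, and we apply the same replacement to its determinant. The norm bound on $Q_j$ used in [5] is unavailable at the origin. Our main new step is an amplification argument that takes its place.

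### B. Contributions

*1) Deterministic Equivalent:* For generally correlated and noncentral square matrices, we show that the ESD is asymptotically determined by the first two moments of the columns. No lower bound on the covariances is assumed, and no least singular value estimate is used.

*2) Circular Law:* We prove the circular law for all doubly stochastic profiles with vanishing entries, and for their correlated analogues.

*3) Arbitrary Profiles:* For continuous entries, we extend the limit of [7] to sparse profiles and remove its admissibility condition.

*4) Counterexamples:* We show that the circular law can fail for entries with atoms, even at polynomial sparsity.

### C. Paper Outline

Section II sets up the model and Section III states the results. Section IV gives two applications, Section V compares the main estimate with solvable examples, and Section VI lists what remains open. The appendices contain the tools and proofs.

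### D. Notations

We write $[n]=\{1,\dots,n\}$, $\mathbf e_j$ for the standard basis vectors, and $(\cdot)^H$ for the conjugate transpose. The spectral norm, Frobenius norm, and spectral radius are $\|\cdot\|$, $\|\cdot\|_F$, and $\rho(\cdot)$. We set $\log^\pm x=\max(\pm\log x,0)$, $0\log0=0$, and $0^0=1$. Constants $K$ do not depend on $n$. The concentration function of a random variable $X$ is $\mathcal L(X,t)=\sup_w\mathbb P(|X-w|\le t)$.

The ESD of $\Sigma$ is $\mu_\Sigma=\frac1n\sum_i\delta_{\lambda_i(\Sigma)}$. We write $\mu_\Sigma\sim\nu_n$ if $\int f\,d\mu_\Sigma-\int f\,d\nu_n\to0$ in probability for every bounded continuous $f$. Limits may be taken along any sequence of dimensions tending to infinity.

## II. Problem Statement

We study the square matrix
$$\Sigma=A+Y=[\xi_1,\dots,\xi_n],\qquad \xi_j=a_j+B_jx_j,\qquad \Omega_j=B_jB_j^H,\tag{2}$$
where $A=[a_1,\dots,a_n]\in\mathbb C^{n\times n}$ and $B_j\in\mathbb C^{n\times d_j}$ are deterministic. The dimensions $d_j$ are arbitrary, and all normalization is absorbed into $B_j$.

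**Assumption 1** (On the Randomness). The entries $[x_j]_i=X_{ij}$ are i.i.d. copies of a real or complex variable $X$ that does not depend on $n$. It satisfies $\mathbb EX=0$, $\mathbb E|X|^2=1$, and
$$\int_0^1\mathcal L(X,t)\,\frac{dt}t<\infty.\tag{3}$$

Condition (3) holds for any bounded density on $\mathbb R$ or $\mathbb C$, and also for many singular laws. It excludes atoms.

**Assumption 2** (On the Energy). $\sup_n\frac1n\big(\|A\|_F^2+\sum_j\operatorname{Tr}\Omega_j\big)<\infty$.

**Assumption 3** (On the Correlations). $\epsilon_n:=\frac1n\sum_j\|\Omega_j\|\to0$.

Assumption 3 says that a typical column has small variance in every direction. No rate is required.

**Remark 1.** Model (1) is the case $A=0$ and $B_j=\operatorname{diag}(\sqrt{s_{1j}},\dots,\sqrt{s_{nj}})$. There $\epsilon_n=\frac1n\sum_j\max_is_{ij}$.

## III. Main Results

The deterministic equivalent is built from the mixed discriminant $D(M_1,\dots,M_n)$, the coefficient of $t_1\cdots t_n$ in $\det(\sum_jt_jM_j)$. By Lemma 1 in Appendix A and the independence of the columns,
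$$Z_n(z):=\mathbb E|\det(\Sigma-zI)|^2=D\big((a_j-z\mathbf e_j)(a_j-z\mathbf e_j)^H+\Omega_j;\ j\in[n]\big).\tag{4}$$
In particular, $Z_n$ does not depend on the law of $X$.

Expanding each $\Omega_j$ into rank-one matrices gives
$$Z_n(z)=|\det(A-zI)|^2+\sum_k|P_k(z)|^2\tag{5}$$
for finitely many polynomials $P_k$ of degree less than $n$. Hence $U_n=\frac1n\log Z_n$ is subharmonic and equals $\log|z|^2+o(1)$ as $|z|\to\infty$. It follows that
$$\mu_n=\frac1{4\pi}\Delta U_n$$
is a probability measure.

### A. Convergence of the Log-Determinant and the ESD

**Theorem 1.** Under Assumption 1, there is a bounded nondecreasing function $\psi$ with $\psi(0+)=0$, depending only on the law of $X$, with the following property. Suppose that $Z=\mathbb E|\det\Sigma|^2>0$ and $0<\epsilon_n<1$, and put
$$\Lambda=\log\Big(1+\frac1n\mathbb E\|\Sigma\|_F^2\Big)-\frac1n\log Z.$$
Then $\Lambda\ge0$ and
$$\frac1n\mathbb E\Big|\log|\det\Sigma|^2-\log Z\Big|\le\psi\Big(\frac{1+\Lambda}{\log(1/\epsilon_n)}\Big)+\frac2n.\tag{6}$$

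*Proof:* Appendix C carries out three steps.

- *Step 1:* Revealing a column multiplies the conditional mean of $|\det\Sigma|^2$ by a quadratic form of mean one. The expected logarithmic loss is always bounded, and it is small if the form has no large eigenvalue.
- *Step 2:* If many unrevealed columns had a large eigenvalue, amplifying those directions would violate Hadamard's inequality.
- *Step 3:* The columns can therefore be ordered so that most losses are small. ∎

**Theorem 2.** Under Assumptions 1–3, $\mu_\Sigma\sim\mu_n$.

*Proof:* See Appendix D. ∎

**Remark 2.** Theorem 2 is a universality principle, since $\mu_n$ depends only on $A$ and the $\Omega_j$. The mean may be non-normal and of full rank, and the covariances may be singular and need not commute.

### B. The Circular Law

**Theorem 3.** Let Assumptions 1 and 3 hold, let $A=0$, and suppose that
$$\operatorname{Tr}\Omega_j=1\ \text{ for all }j,\qquad \sum_j\Omega_j=I.\tag{7}$$
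Then $\mu_Y$ converges weakly in probability to the uniform measure on the unit disc. In particular, under Assumption 1, the circular law holds for (1) whenever $S$ is doubly stochastic and $\max s_{ij}\to0$.

*Proof:* See Appendices E and F. ∎

### C. Arbitrary Variance Profiles

Consider (1) with any nonnegative $S$. For $r=|z|^2$, the relevant fixed-point equations are
$$q_i=\frac{[S^Tq]_i}{r+[S^Tq]_i[S\tilde q]_i},\qquad \tilde q_i=\frac{[S\tilde q]_i}{r+[S^Tq]_i[S\tilde q]_i},\qquad i\in[n].\tag{8}$$
These are the master equations of [7]. They also arise formally from the system in [5] on taking the mean $-zI$, rescaling, and sending the spectral parameter to zero.

To cover reducible profiles, we define the limit variationally. Let $\mathcal C$ be the set of nonnegative matrices $M=(m_{ij})$ that vanish wherever $S$ does and satisfy
$$\alpha_i:=\sum_jm_{ij}=\sum_jm_{ji}\le1,\qquad i\in[n].$$
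For $r>0$, put
$$\Psi_r(M)=\sum_{i,j}m_{ij}\log\frac{s_{ij}\alpha_i}{e\,m_{ij}}+\sum_i(1-\alpha_i)\log\frac r{1-\alpha_i},\qquad \mathcal V_n(r)=\frac1n\max_{M\in\mathcal C}\Psi_r(M).\tag{9}$$
This is a form of the Bethe approximation to the permanent [21], adapted to small entries.

**Proposition 1.** All maximizers in (9) have the same row sums $\alpha_i(r)$. There is a rotation-invariant probability measure $\nu_n$ such that, for $r>0$ and $z\ne0$,
$$\nu_n\{|w|^2\le r\}=F_n(r):=1-\frac1n\sum_i\alpha_i(r),\qquad \int\log|z-w|^2\,\nu_n(dw)=\mathcal V_n(|z|^2).$$
If $r\ge\rho(S)$, then $F_n(r)=1$ and $\mathcal V_n(r)=\log r$. If (8) has a positive solution, then $F_n(r)=1-\frac1nq^TS\tilde q$.

**Theorem 4.** For model (1) under Assumptions 1–3, we have $U_n(z)-\mathcal V_n(|z|^2)\to0$ for every $z\ne0$, and $\mu_Y\sim\nu_n$.

*Proof:* Both statements are proved in Appendix G. ∎

**Remark 3.** If $S$ is irreducible, then (8) has a positive solution for $0<r<\rho(S)$ by [7], so $\nu_n$ is the measure constructed there. Theorem 4 needs neither admissibility nor $s_{ij}=O(1/n)$. Unlike [7], it needs (3).

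### D. Entries with Atoms

**Theorem 5.** Consider (1) without condition (3). In each case below, there are doubly stochastic profiles with entries in $\{0,1/d\}$ for which $\mu_Y(\{0\})\to1$ in probability.

1. $\mathbb P(X=0)>0$ and $d=\lfloor n^{1/3}/\log n\rfloor$.
2. $X$ has an atom and $d=\lfloor(\log n)^{1/3}\rfloor$.

*Proof:* See Appendix H. ∎

**Remark 4.** The first case gives a negative answer to the question in [4] for every $c<1/3$, even for bounded symmetric entries. With Gaussian entries, the same profiles obey the circular law by Theorem 3. The second case shows that Theorem 3 fails for every law with an atom.

## IV. Applications

### A. Networks and Band Matrices

Theorem 3 applies to i.i.d. weights on any digraph whose in-degrees and out-degrees all equal $d\to\infty$. No expansion or connectivity is needed. It also covers periodic band matrices on tori of any dimension, with any diverging bandwidth. Without periodicity, the limit can change.

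**Corollary 1.** Let Assumption 1 hold. Let $f$ be a bounded, piecewise continuous probability density supported in $[-1,1]$, with mass on both sides of $0$. In (1), take $s_{ij}=W^{-1}f((j-i)/W)$, where $W\to\infty$ and $W/n\to0$. Then $\mu_Y$ converges weakly in probability to the uniform measure on the centered disc of radius $\varrho$, where
$$\varrho^2=\min_{\beta\in\mathbb R}\int e^{\beta x}f(x)\,dx.$$

*Proof:* See Appendix I. ∎

**Remark 5.** If $\int xf(x)\,dx\ne0$, then $\varrho<1$, while the periodic version has radius one. The two matrices differ in only $o(n)$ rows. The limiting singular value distributions of their shifts therefore cannot distinguish them, but $U_n$ does.

### B. Cascaded Channels of Arbitrary Depth

A cascade of $L$ linear stages has transfer matrix $\Pi=H_L\cdots H_1$. Its eigenvalue distribution is known for i.i.d. entries and fixed $L$ [22], and for complex Gaussian entries and varying $L$ [23].

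**Corollary 2.** Let Assumption 1 hold. Let $H_1,\dots,H_L$ be independent $d\times d$ matrices of the form (1), with doubly stochastic profiles whose entries tend to zero uniformly as $d\to\infty$. For any sequence $L=L(d)$, the empirical distribution of $|\lambda_i(\Pi)|^{2/L}$ converges weakly in probability to the uniform law on $[0,1]$.

*Proof:* Let $Y$ be the $dL\times dL$ matrix with $H_l$ in block $(l+1,l)$, with indices taken modulo $L$. Then $\det(zI-Y)=\det(z^LI-\Pi)$, so the eigenvalues of $Y$ are the $L$-th roots of those of $\Pi$. Theorem 3 applies to $Y$, and $|z|^2$ is uniform on $[0,1]$ under the circular law. ∎

## V. Exactly Solvable Examples

In place of simulations, we compute the gap $\Gamma=\frac1n(\log Z-\mathbb E\log|\det Y|^2)$ for two complex Gaussian models.

**Block-diagonal profile:** Take $d\times d$ blocks with variances $1/d$. The squared modulus of a block determinant is $d^{-d}$ times a product of independent Gamma variables $\gamma_k$ of shapes $k=1,\dots,d$. Thus $\Gamma=\frac1d\sum_{k\le d}(\log k-\mathbb E\log\gamma_k)$. This is positive for fixed $d$ and asymptotic to $(\log d)/(2d)$. The gap therefore need not vanish without Assumption 3.

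**Triangular profile:** Take $s_{ij}=1/n$ for $i\le j$ and zero otherwise. Then $\epsilon_n=1/n$ and $\Lambda=\log n+O(1)$, while $\Gamma$ equals Euler's constant. The sufficient condition $1+\Lambda=o(\log(1/\epsilon_n))$ in Theorem 1 therefore cannot be relaxed to $O(\log(1/\epsilon_n))$.

## VI. Conclusion

For entries satisfying (3), the mean squared characteristic polynomial determines the limiting spectrum at any sparsity allowed by Assumption 3. This gives the circular law for every doubly stochastic profile with vanishing entries. For entries with atoms, that statement is false. We do not decide whether the circular law holds at every polynomial sparsity for atomic laws with no atom at zero, such as random signs. Local laws and almost sure convergence are also left open.

## Appendix A. Mathematical Tools

**Lemma 1.** The function $D$ is multilinear, and $D(v_1v_1^H,\dots,v_nv_n^H)=|\det[v_1,\dots,v_n]|^2$. For positive semidefinite $M_j$,
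$$0\le D(M_1,\dots,M_n)\le\prod_j\operatorname{Tr}M_j.$$

*Proof:* Expanding the determinant by columns gives multilinearity. The rank-one formula follows from $\det(\sum_jt_jv_jv_j^H)=|\det[v_1,\dots,v_n]|^2\prod_jt_j$. For the bounds, decompose each $M_j$ spectrally and apply Hadamard's inequality. ∎

**Lemma 2** (Kolmogorov–Rogozin [24]). For independent real variables $T_i$ and numbers $0<\lambda_i\le\lambda$,
$$\mathcal L\Big(\sum_iT_i,\lambda\Big)\le K\lambda\Big(\sum_i\lambda_i^2\big(1-\mathcal L(T_i,\lambda_i)\big)\Big)^{-1/2},$$
where $K$ is absolute.

A polynomial is *stable* if it is identically zero, or has no zero at which all variables have positive imaginary part.

**Lemma 3** ([25, Section 2]). For positive semidefinite $M_j$, the polynomial $\det(\sum_jt_jM_j)$ is stable. Stability is preserved by identifying two variables, by differentiating, and by fixing a variable at a real value.

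**Lemma 4** ([26, Theorem 2.7]). Let $H=C_0+\sum_kg_kC_k$, with Hermitian $C_k$ and i.i.d. standard real Gaussians $g_k$. Let $H_{\rm free}$ be obtained by replacing the $g_k$ with free standard semicircular elements. Put $\sigma^2=\|\sum_{k\ge1}C_k^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $H$. With normalized traces $\operatorname{tr}$ and $\varphi$, for every integer $p\ge1$,
$$\big|(\mathbb E\operatorname{tr}H^{2p})^{1/2p}-\varphi(H_{\rm free}^{2p})^{1/2p}\big|\le2p^{3/4}\sqrt{\sigma v}.$$

**Lemma 5.** Under Assumption 1, there is a concave nondecreasing function $\omega:[0,1]\to[0,\infty)$ with $\omega(0+)=0$ such that the following holds. Let $x$ have i.i.d. entries distributed as $X$. Let $b$ and $C$ be deterministic, of any compatible sizes, with $\|b\|^2+\|C\|_F^2=1$. Then
$$\mathbb E\log^-\|b+Cx\|^2\le\omega(\|C\|^2).$$

## Appendix B. Proof of Lemma 5

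*Scalar small balls.* We claim that if $|\beta|^2+\|c\|^2=1$, then
$$\mathbb P(|\beta+c^Tx|\le t)\le\mathcal L(X,t^{1/2})+Kt^{1/4},\qquad 0<t\le1.\tag{10}$$
We may assume $t\le1/16$. If some $|c_i|\ge t^{1/2}$, condition on the other coordinates. If $\|c\|\le t^{1/4}$, then $|\beta|-t\ge1/2$, and Chebyshev's inequality gives the bound $4t^{1/2}$.

In the remaining case, use (3) to fix $r_0\le1$ with $\mathcal L(X,2r_0)\le1/2$. For each $c_i\neq0$, the real or the imaginary part of $c_iX$ has concentration at most $3/4$ at radius $r_0|c_i|$. Otherwise $c_iX$ would lie in a disc of radius $2r_0|c_i|$ with probability greater than $1/2$.

One of these two choices works for indices carrying at least half of $\|c\|^2$. Apply Lemma 2 to that part of $c^Tx$, with $\lambda_i=r_0|c_i|$ and $\lambda=t^{1/2}$. The resulting bound is $Kt^{1/2}/\|c\|\le Kt^{1/4}$, which proves (10).

*Vector small balls.* Put $y=b+Cx$ and $M=bb^H+CC^H$, so that $\operatorname{Tr}M=1$. Let $g$ be an independent standard complex Gaussian vector. Then
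$$\mathbb P(g^HMg\le t)\le e\,\mathbb Ee^{-g^HMg/t}=\frac e{\det(I+M/t)}\le et.$$
Given $y$, the event $|g^Hy|\le\|y\|$ has probability at least $1/2$. Given $g$ with $g^HMg>t$, apply (10) to $g^Hy/\sqrt{g^HMg}$ at radius $t^{1/2}$. Together these give
$$\mathbb P(\|y\|\le t)\le2\,\mathbb P(|g^Hy|\le t)\le2\mathcal L(X,t^{1/4})+Kt^{1/8}.$$
Hence $\zeta=\|y\|^2$ satisfies $\mathbb P(\zeta\le e^{-u})\le h(u):=2\mathcal L(X,e^{-u/8})+Ke^{-u/16}$. By (3), $h$ is integrable on $(0,\infty)$.

*Concentration.* Let $N=C^HC$ and $\theta=\|N\|$. Then
$$\zeta-1=2\operatorname{Re}(b^HCx)+\sum_{i\ne k}N_{ik}\bar x_ix_k+\sum_iN_{ii}(|x_i|^2-1).$$
Since $\|N\|_F^2\le\theta$, the first two terms have second moments at most $4\theta$ and $2\theta$. Truncating $|x_i|^2$ at level $T$ in the third term gives
$$\mathbb E|\zeta-1|\le\gamma(\theta):=\inf_{T>0}\Big[(4+T)\sqrt\theta+2\,\mathbb E|X|^2\mathbf 1_{\{|X|^2>T\}}\Big].$$
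The function $\gamma$ is concave and nondecreasing, and $\gamma(0+)=0$. Therefore
$$\mathbb E\log^-\zeta\le\omega(\theta):=\int_0^\infty\min\Big\{h(u),\frac{\gamma(\theta)}{1-e^{-u}}\Big\}\,du.$$
This function is finite, concave, and nondecreasing. Dominated convergence gives $\omega(0+)=0$. ∎

## Appendix C. Proof of Theorem 1

*Step 1: The column martingale.* Let $R_j=a_ja_j^H+\Omega_j$. For $J\subset[n]$, let $\mathcal F_J$ be generated by the columns in $J$, and put
$$Z_J=\mathbb E\big[|\det\Sigma|^2\,\big|\,\mathcal F_J\big]=D\big(\xi_k\xi_k^H,\ k\in J;\ R_k,\ k\notin J\big).$$
Fix $j\notin J$ and replace $R_j$ on the right by a variable matrix $M$. The result is linear in $M$ and nonnegative for $M\succeq0$. It thus equals $\operatorname{Tr}(G_{J,j}M)$ for an $\mathcal F_J$-measurable matrix $G_{J,j}\succeq0$. This matrix plays the role of the leave-one-out resolvent:
$$Z_{J\cup\{j\}}=\xi_j^HG_{J,j}\xi_j,\qquad Z_J=a_j^HG_{J,j}a_j+\operatorname{Tr}\Omega_jG_{J,j}.$$

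When $Z_J>0$, define
$$\theta_{J,j}=\|B_j^HG_{J,j}B_j\|/Z_J\in[0,1].$$
Apply Lemma 5 conditionally on $\mathcal F_J$, with $b=(G_{J,j}/Z_J)^{1/2}a_j$ and $C=(G_{J,j}/Z_J)^{1/2}B_j$. By induction from $Z_\emptyset=Z$, every $Z_J$ is almost surely positive with integrable logarithm. By concavity of $\omega$,
$$\mathbb E\log Z_J-\mathbb E\log Z_{J\cup\{j\}}\le\omega(\mathbb E\theta_{J,j}).\tag{11}$$
In particular, we obtain a bound of the type in [13]:
$$\mathbb E\log Z_J\ge\log Z-n\omega(1).\tag{12}$$

*Step 2: Amplification.* Fix $J$ and the revealed columns. For $j\notin J$, let $u_j$ be a top unit eigenvector of $B_j^HG_{J,j}B_j$, and put $E_j=B_ju_ju_j^HB_j^H$. Then
$$0\preceq E_j\preceq R_j,\qquad \operatorname{Tr}E_j\le\|\Omega_j\|,\qquad \operatorname{Tr}(G_{J,j}E_j)=\theta_{J,j}Z_J.$$
By Lemma 1, the polynomial
$$f(y)=D\big(\xi_k\xi_k^H,\ k\in J;\ (R_j-E_j)+yE_j,\ j\notin J\big)$$
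has nonnegative coefficients. It satisfies $f(1)=Z_J$ and $f'(1)=Z_J\sum_{j\notin J}\theta_{J,j}$.

Jensen's inequality gives $f(y)\ge f(1)\,y^{f'(1)/f(1)}$. Take $y=1/\epsilon_n$ and bound $f(y)$ from above by Lemma 1:
$$\log Z_J+\log(1/\epsilon_n)\sum_{j\notin J}\theta_{J,j}\le\sum_{k\in J}\log\|\xi_k\|^2+\sum_{j\notin J}\log\Big(\operatorname{Tr}R_j+\frac{\|\Omega_j\|}{\epsilon_n}\Big).$$
By concavity of the logarithm and the definition of $\epsilon_n$, the expectation of the right side is at most $n\log(1+\frac1n\mathbb E\|\Sigma\|_F^2)$. The case $J=\emptyset$ shows that $\Lambda\ge0$. For general $J$, (12) yields
$$\sum_{j\notin J}\mathbb E\theta_{J,j}\le n\kappa,\qquad \kappa:=\frac{\Lambda+\omega(1)}{\log(1/\epsilon_n)}.\tag{13}$$

*Step 3: Ordering the columns.* Starting from $J=\emptyset$, repeatedly add the index $j\notin J$ that minimizes $\mathbb E\theta_{J,j}$. This order is deterministic. When $k$ columns remain, (13) gives $\mathbb E\theta_{J,j}\le\min(1,n\kappa/k)$. Summing (11),
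$$\log Z-\mathbb E\log|\det\Sigma|^2\le\sum_{k=1}^n\omega\big(\min(1,n\kappa/k)\big)\le n\int_0^1\omega\big(\min(1,\kappa/u)\big)\,du.$$

Define $\psi(x)=\int_0^1\omega(\min(1,K_0x/u))\,du$, with $K_0=\max(1,\omega(1))$. It is bounded and nondecreasing, and $\psi(0+)=0$. Finally, $\zeta=|\det\Sigma|^2/Z$ has mean one, and $|\log\zeta|\le-\log\zeta+2\zeta$. This proves (6). ∎

## Appendix D. Proof of Theorem 2

If $\epsilon_n=0$, then $\mu_\Sigma=\mu_n$, so assume $0<\epsilon_n<1$. Fix a disc $\mathbb B$, and let $\Lambda_n(z)$ be the quantity $\Lambda$ for $\Sigma-zI$. By (5) and Assumption 2, for $z\in\mathbb B$ outside the spectrum of $A$,
$$0\le\Lambda_n(z)\le K+\frac2n\sum_i\log^-|z-\lambda_i(A)|.$$
Thus $\Lambda_n$ is bounded in $L^1(\mathbb B)$, and $(1+\Lambda_n)/\log(1/\epsilon_n)\to0$ in measure. Since $\psi$ is bounded, Theorem 1 gives
$$\mathbb E\int_{\mathbb B}\Big|\frac1n\log|\det(\Sigma-zI)|^2-U_n(z)\Big|\,d^2z\to0.\tag{14}$$

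Let $\nu_n=\frac1{4\pi}\Delta V_n$ be any probability measures with $U_n-V_n\to0$ in $L^1_{\rm loc}$. For $f\in C_c^\infty(\mathbb C)$,
$$\int f\,d\mu_\Sigma-\int f\,d\nu_n=\frac1{4\pi}\int\Delta f(z)\Big(\frac1n\log|\det(\Sigma-zI)|^2-V_n(z)\Big)d^2z,$$
which tends to zero in mean by (14).

Schur's inequality gives $\mathbb E\int|z|^2d\mu_\Sigma\le\frac1n\mathbb E\|\Sigma\|_F^2\le K$. Testing against a smooth cutoff then shows that $(\nu_n)$ is tight. Uniform approximation on compact sets extends the convergence to all bounded continuous $f$. Hence $\mu_\Sigma\sim\nu_n$, and the choice $V_n=U_n$ proves the theorem. ∎

When $A=0$, (5) and Lemma 1 give
$$\log|z|^2\le U_n(z)\le\log(|z|^2+K).\tag{15}$$
If $V_n$ obeys bounds of the same form, then pointwise convergence of $U_n-V_n$ to zero for $z\ne0$ already implies $\mu_Y\sim\nu_n$. We use this below.

## Appendix E. A Lower Bound on the Mean Squared Determinant

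The next lemma adapts the capacity method of Gurvits [17], in its version with fractional exponents [18], to noncentral columns.

**Lemma 6.** For every $\alpha\in[0,1]^n$,
$$\mathbb E|\det\Sigma|^2\ge\prod_j\Big(\frac{\alpha_j}e\Big)^{\alpha_j}\inf_{u,t>0}\frac{p(u,t)}{\prod_ju_j^{1-\alpha_j}t_j^{\alpha_j}},\qquad p(u,t)=\det\Big(\sum_j\big(u_ja_ja_j^H+t_j\Omega_j\big)\Big).$$

*Proof:* Set $p_0=p$ and $p_k=(\partial_{u_k}+\partial_{t_k})p_{k-1}|_{u_k=t_k=0}$. This operation amounts to identifying $u_k$ with $t_k$, differentiating, and evaluating at zero. By Lemma 3, each $p_k$ is stable. By the Cauchy–Binet formula, it has nonnegative coefficients and degree at most one in every $u_j$. Also $p_n=\mathbb E|\det\Sigma|^2$.

Fix all but one pair of variables at positive values. By induction, it suffices to show that a stable polynomial $P(u,t)=f(t)+ug(t)$ with nonnegative coefficients satisfies
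$$\inf_{u,t>0}\frac{P(u,t)}{u^{1-\alpha}t^\alpha}\le\Big(\frac e\alpha\Big)^\alpha\big(g(0)+f'(0)\big).\tag{16}$$
If $f(0)=0$, let $u=t\to0$ and use $(e/\alpha)^\alpha\ge1$.

Suppose that $f_0=f(0)>0$. The polynomial $f=P(0,\cdot)$ has only negative real roots, so $f(t)\le f_0e^{tf'(0)/f_0}$ for $t\ge0$. For $\operatorname{Im}t>0$ we have $\operatorname{Im}(g/f)\le0$, since otherwise $u=-f/g$ would give a forbidden zero of $P$. Hence $g/f$ is nonincreasing on $[0,\infty)$. For any $b>g(0)$ and $c>f'(0)$, it follows that
$$P(u,t)\le(f_0+ub)\,e^{tc/f_0}.$$

For $0<\alpha<1$, take $u=(1-\alpha)f_0/(\alpha b)$ and $t=\alpha f_0/c$. The ratio in (16) is then at most
$$\Big(\frac e\alpha\Big)^\alpha\Big(\frac b{1-\alpha}\Big)^{1-\alpha}\Big(\frac c\alpha\Big)^\alpha\le\Big(\frac e\alpha\Big)^\alpha(b+c).$$
For $\alpha=0$, let $t\to0$ and $u\to\infty$. For $\alpha=1$, take $t=f_0/c$ and let $u\to0$. Letting $b\downarrow g(0)$ and $c\downarrow f'(0)$ proves (16). ∎

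## Appendix F. Proof of Theorem 3

Assumption 2 follows from (7). Fix $z\ne0$ and put $r=|z|^2$. The circular law equals $\frac1{4\pi}\Delta V$, where $V(z)=r-1$ for $r\le1$ and $V(z)=\log r$ otherwise. By Appendix D, it suffices to show that $U_n(z)\to V(z)$.

*Lower bound.* For $r\ge1$, use (15). For $r<1$, apply Lemma 6 to $Y-zI$ with $\alpha_j=1-r$. The function
$$\log\det\Big(r\operatorname{diag}(u)+\sum_jt_j\Omega_j\Big)-r\sum_j\log u_j-(1-r)\sum_j\log t_j$$
is convex in $(\log u,\log t)$, because the determinant has nonnegative coefficients. At $u_j=1$ and $t_j=1-r$, condition (7) shows that the matrix equals $I$ and the gradient vanishes. The minimum is therefore $-n(1-r)\log(1-r)$, and Lemma 6 gives $U_n(z)\ge r-1$.

*Upper bound.* Since $U_n$ does not depend on the law of $X$, take $X$ standard complex Gaussian. By (15), $\Lambda_n(z)$ is bounded. Theorem 1 then gives, for fixed $\eta>0$,
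$$U_n(z)\le\frac1n\mathbb E\log\det\big((Y-zI)(Y-zI)^H+\eta I\big)+o(1).\tag{17}$$

Form $Y'$ by setting to zero the columns with $\|\Omega_j\|>\sqrt{\epsilon_n}$. There are at most $n\sqrt{\epsilon_n}$ of them, so $\mathbb E\|Y-Y'\|_F^2\le n\sqrt{\epsilon_n}$. The map $x\mapsto\log(x^2+\eta)$ is Lipschitz. By the Hoffman–Wielandt inequality for singular values, we may replace $Y$ by $Y'$ in (17).

The free model of $Y$ is $Y_{\rm free}=\sum_{j,k}C_{kj}\otimes c_{kj}$, where $C_{kj}=B_j\mathbf e_k\mathbf e_j^H$ and the $c_{kj}$ are free standard circular elements. By (7),
$$\sum_{j,k}C_{kj}C_{kj}^H=\sum_{j,k}C_{kj}^HC_{kj}=I.$$
Its $*$-moments are sums over noncrossing pairings that match the element with its adjoint. Removing adjacent pairs one at a time shows that each pairing contributes one. Thus $Y_{\rm free}$ is itself a standard circular element $c$. The elements $Y'_{\rm free}$ are bounded in norm and lie within $\epsilon_n^{1/4}$ of $Y_{\rm free}$ in $L^2$, so their $*$-moments converge to those of $c$.

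Apply Lemma 4 to the Hermitian dilation of $Y'-zI$, for which $\sigma\le1$ and $v^2\le2\sqrt{\epsilon_n}$. The expected ESD of $(Y'-zI)(Y'-zI)^H$ converges in moments to the compactly supported law of $|c-z|^2$. Therefore
$$\limsup_nU_n(z)\le\varphi\big(\log(|c-z|^2+\eta)\big).$$
As $\eta\downarrow0$, the right side decreases to $\varphi(\log|c-z|^2)$. This equals $V(z)$, because the Brown measure of $c$ is uniform on the unit disc [27]. ∎

## Appendix G. Proofs of Proposition 1 and Theorem 4

### A. The Variational Problem

The set $\mathcal C$ is compact and convex, and $\Psi_r$ is continuous on it. The first sum in (9) is concave in $M$, and the second is strictly concave in $\alpha$. Hence the maximizing $\alpha$ is unique.

Let $r\ge\rho(S)$ and $r'>r$. The vector $v=(r'I-S)^{-1}\mathbf 1$ is positive and satisfies $Sv\le r'v$. Since $M$ has equal row and column sums, Jensen's inequality gives
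$$\sum_{i,j}m_{ij}\log\frac{s_{ij}\alpha_i}{m_{ij}}=\sum_{i,j}m_{ij}\log\frac{s_{ij}v_j\alpha_i}{v_im_{ij}}\le\sum_i\alpha_i\log r'.$$
Let $r'\downarrow r$ and use $-(1-\alpha)\log(1-\alpha)\le\alpha$. We get $\Psi_r(M)\le n\log r=\Psi_r(0)$. Thus $F_n(r)=1$ and $\mathcal V_n(r)=\log r$.

As a function of $\log r$, $\mathcal V_n$ is a maximum of affine functions over a compact set, and all maximizers have slope $F_n(r)$. It is therefore convex and differentiable, with derivative $F_n(r)\in[0,1]$. So $F_n$ is continuous and nondecreasing, and it defines $\nu_n$, with mass $F_n(0+)$ at the origin.

The potential of $\nu_n$ at $|z|^2=r$ is $\int\log\max(r,|w|^2)\,\nu_n(dw)$. It has the same derivative in $\log r$ as $\mathcal V_n$, and the two agree for large $r$. They are therefore equal.

Finally, let $(q,\tilde q)$ be a positive solution of (8), and put $m_{ij}=q_is_{ij}\tilde q_j$. Its $i$-th row sum and $i$-th column sum both equal
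$$\alpha_i=\frac{[S^Tq]_i[S\tilde q]_i}{r+[S^Tq]_i[S\tilde q]_i}\in(0,1),$$
and $\alpha_i(1-\alpha_i)=rq_i\tilde q_i$. Regarding $\alpha_i$ as the row sum, we have on the support of $S$
$$\frac{\partial\Psi_r}{\partial m_{ij}}=\log\frac{s_{ij}\alpha_i(1-\alpha_i)}{r\,m_{ij}}=\log\tilde q_i-\log\tilde q_j.$$
This gradient is orthogonal to every element of $\mathcal C$. By concavity, $M$ is a maximizer, which proves Proposition 1. ∎

### B. The Lower Bound

Fix $z\ne0$, $r=|z|^2$, and $M\in\mathcal C$. For $Y-zI$, the polynomial in Lemma 6 is $p=\prod_i(ru_i+\sum_js_{ij}t_j)$. The weighted arithmetic–geometric mean inequality gives
$$\log p\ge\sum_i(1-\alpha_i)\log\frac{ru_i}{1-\alpha_i}+\sum_{i,j}m_{ij}\log\frac{s_{ij}t_j}{m_{ij}}.$$
The coefficient of $\log t_j$ is $\alpha_j$, so Lemma 6 yields $\log Z_n(z)\ge\Psi_r(M)$. Hence
$$\log r\le\mathcal V_n(r)\le U_n(z).\tag{18}$$

### C. The Upper Bound

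We use the random-order entropy method of [19], [20], with an extra step for the diagonal shift. Since all matrices in (4) are diagonal,
$$Z_n(z)=\operatorname{per}(S+rI)=\sum_{T\subset[n]}\ \sum_{\pi\in\operatorname{Sym}(T)}r^{n-|T|}\prod_{j\in T}s_{\pi(j)j}.$$
Draw $(T,\pi)$ with probability proportional to its term, and put $m_{ij}=\mathbb P(j\in T,\ \pi(j)=i)$. Then $M\in\mathcal C$ and $\alpha_j=\mathbb P(j\in T)$. Writing $\mathsf H$ for Shannon entropy,
$$\log Z_n(z)=\mathsf H(T)+\mathsf H(\pi\mid T)+\sum_{i,j}m_{ij}\log s_{ij}+\sum_j(1-\alpha_j)\log r.\tag{19}$$

In the notation of Appendix C, applied to $Y-zI$,
$$m_{ij}=s_{ij}[G_{\emptyset,j}]_{ii}/Z_n(z)\le\theta_j:=\theta_{\emptyset,j}.$$
By (13) and (15), $\bar\theta=\frac1n\sum_j\theta_j\to0$. Fix $\tau\in(0,1)$ and set
$$w_{ij}=\frac{m_{ij}}{\alpha_i+\tau}\le\frac{\theta_j}\tau,\qquad N_j=\sum_{i\in T}w_{ij}.$$
Note that $\mathbb EN_j\le\alpha_j$.

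*The permutation.* Give the columns independent uniform labels $y_j\in[0,1]$. Reveal $\pi(j)$, $j\in T$, in decreasing order of label. Let $N_j^*$ be the sum of $w_{ij}$ over the rows $i\in T$ still unused when $j$ is reached. The chain rule and Gibbs' inequality, with trial probabilities $w_{ij}/N_j^*$, give
$$\mathsf H(\pi\mid T)\le\mathbb E\sum_{j\in T}\log\frac{N_j^*}{w_{\pi(j)j}}.$$

Given $(T,\pi,y_j)$, each row of $T$ other than $\pi(j)$ is unused with probability $y_j$. The conditional mean of $N_j^*$ is thus at most
$$\theta_j/\tau+y_jN_j\le(N_j+\tau)(y_j+\theta_j/\tau^2).$$
We use Jensen's inequality, the bound $\int_0^1\log(y+b)\,dy\le-1+2\sqrt b$, and $\alpha_i\log(1+\tau/\alpha_i)\le\tau$. These give
$$\mathsf H(\pi\mid T)\le\sum_{i,j}m_{ij}\log\frac{\alpha_i}{e\,m_{ij}}+\sum_j\mathbb E\big[\mathbf 1_{\{j\in T\}}\log(N_j+\tau)\big]+\tau n+\frac2\tau\sum_j\sqrt{\theta_j}.\tag{20}$$

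*The subset.* Let $O\subset[n]$ be independent of $T$ and contain each index independently with probability $\tau$. Put $\widehat N_j=\tau^{-1}\sum_{i\in T\cap O}w_{ij}$. Given $T$, it has mean $N_j$ and variance at most $\theta_jN_j/\tau^2$. Hence
$$\mathbb E\big|\log(\widehat N_j+\tau)-\log(N_j+\tau)\big|\le\sqrt{\theta_j}/\tau^2.\tag{21}$$

By the chain rule,
$$\mathsf H(T)\le\tau n+\sum_j\mathsf H\big(\mathbf 1_{\{j\in T\}}\mid O,\,T\cap O\big).$$
Apply Gibbs' inequality with trial weights $\widehat N_j+\tau$ for $j\in T$ and $1-\alpha_j$ for $j\notin T$. The sum of these weights has mean at most $1+\tau$, so
$$\mathsf H(T)\le2\tau n-\sum_j(1-\alpha_j)\log(1-\alpha_j)-\sum_j\mathbb E\big[\mathbf 1_{\{j\in T\}}\log(\widehat N_j+\tau)\big].\tag{22}$$

Combining (19)–(22),
$$U_n(z)\le\frac1n\Psi_r(M)+3\tau+3\sqrt{\bar\theta}/\tau^2.$$
Let $n\to\infty$ and then $\tau\to0$. With (18), this shows that $U_n(z)-\mathcal V_n(r)\to0$. Appendix D completes the proof of Theorem 4. ∎

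## Appendix H. Proof of Theorem 5

We construct digraphs, with loops allowed, in which every in-degree and out-degree equals $d$. The profile is the adjacency matrix divided by $d$. In each case, choose the number $L$ of layers so that between $d$ and $2d-1$ vertices are left over. These form a separate $d$-regular circulant component.

*Case 1.* Take layers $V_1,\dots,V_L$ of size $d$, with all arcs from $V_l$ to $V_{l+1}$ for $l<L$. Let $\ell=\lceil\log^2n\rceil$. For every $(u,v)\in V_L\times V_1$, add a return path
$$u\to y_1\to\cdots\to y_\ell\to v$$
through new vertices. Attach $d-1$ further new vertices to each $y_k$. On this set of $d$ vertices, include all arcs and loops except the loop at $y_k$. All degrees now equal $d$.

The return paths and their attachments use $d^3\ell=O(n/\log n)$ vertices. Thus the layers contain $n-o(n)$ vertices.

Let $p=\mathbb P(X=0)$. With probability at least $1-d^2(1-p)^{\ell+1}\to1$, every return path contains an arc whose entry is zero. A directed cycle through a layer vertex must traverse an entire return path. On this event, therefore, no layer vertex lies on a cycle of nonzero entries.

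Ordering the strongly connected components makes $Y$ block triangular, with a $1\times1$ zero block for each layer vertex. Hence $n-o(n)$ eigenvalues vanish.

*Case 2.* Use the same layers, and join $V_L$ to $V_1$ directly by all $d^2$ arcs. Suppose $X$ has an atom of mass $p$. Each of the $L$ blocks has all its entries at this atom with probability $p^{d^2}=n^{-o(1)}$, independently of the others. Since $L=n^{1-o(1)}$, some block has rank at most one with probability tending to one.

On the layers, $Y^L$ is block diagonal, and each diagonal block is a product containing that block. So $Y$ has at most $L+2d=o(n)$ nonzero eigenvalues. ∎

## Appendix I. Proof of Corollary 1

Let $\beta_n$ minimize $W^{-1}\sum_kf(k/W)e^{\beta k/W}$, and let $\varrho_n^2$ be the minimum. These convex functions converge locally uniformly to a coercive limit. Hence $\beta_n$ is bounded and $\varrho_n\to\varrho$.

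A diagonal similarity multiplies $Y_{ij}$ by $e^{\beta_n(j-i)/(2W)}$. After this similarity and division by $\varrho_n$, the profile becomes $s_{ij}=g_n(j-i)$. Here $g_n$ is a probability distribution on the integers in $[-W,W]$, with mean zero and $\max g_n=O(1/W)$. Assumptions 2 and 3 hold, and all row sums are at most one. In particular, $\mathcal V_n(r)=\log r$ for $r\ge1$. By Theorem 4 and Appendix D, it remains to show that $\mathcal V_n(r)\to r-1$ for $0<r<1$.

For the upper bound, Jensen's inequality gives $\sum_jm_{ij}\log(s_{ij}\alpha_i/m_{ij})\le0$. Also $-\alpha+(1-\alpha)\log\frac r{1-\alpha}\le r-1$. Thus $\mathcal V_n(r)\le r-1$.

For the lower bound, write $g_n$ as a mixture of $\delta_0$ and mean-zero two-point laws $\frac b{a+b}\delta_a+\frac a{a+b}\delta_{-b}$. The cyclic shift by $a$ on an interval of $a+b$ integers moves $b$ points by $a$ and $a$ points by $-b$. Summing its translates over $\mathbb Z$, each with weight $1/(a+b)$, reproduces the profile of that two-point law.

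Keep the loops and the translates contained in $[n]$. This gives a matrix $S'\le S$ with equal row and column sums $\sigma_i\le1$, where $\sigma_i=1$ for all but $O(W)$ indices. Taking $M=(1-r)S'$, so that $\alpha_i=(1-r)\sigma_i$, yields
$$\mathcal V_n(r)\ge\frac1n\sum_i\Big[\alpha_i\log\frac{\sigma_i}e+(1-\alpha_i)\log\frac r{1-\alpha_i}\Big]=r-1+O(W/n).\qquad∎$$
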